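# The Hochschild cohomology of a block is nonzero in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a block of a finite group algebra with a nontrivial defect group. We prove that $HH^n(B)\ne0$ for every $n\ge0$. The case $n=1$ is Linckelmann's conjecture. We also prove that the Lie algebra $HH^1(B)$ is simple if and only if $B$ is nilpotent with an elementary abelian defect group of order at least 3. Both results follow from the non-vanishing of the Batalin–Vilkovisky operator on $HH^1(B)$, which we establish at every prime.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$.

Benson, Kessar and Linckelmann [BKL1] used the Lie algebra $HH^1(B)$ to study blocks $B$ of defect two with one simple module. Along the way they showed that $HH^1(A)\neq0$ for every non-simple local symmetric algebra $A$. The Morita equivalence problem that motivated them has since been solved by Jiang, Zhang and Zhou [JZZ]. We answer two basic questions about $HH^1$ of an arbitrary block.

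**Is $HH^1(B)$ nonzero whenever $B$ has positive defect?** This question of Linckelmann [Li1] is known as Linckelmann's conjecture. The best previous results are the following.

- Fleischmann, Janiszczak and Lempken [FJL] proved that $HH^1(kG)\ne0$ if $p$ divides $|G|$.
- Antrobus, Briggs and Rubio y Degrassi [ABR] proved the conjecture for symmetric, alternating and general linear groups, for groups of Lie type in defining characteristic, and for blocks of maximal defect when $p>5$.
- Antrobus, Rubio y Degrassi and Wen [ARW] proved it for the sporadic simple groups.
- Antrobus [An] treats the primes $p>5$, and proves the conjecture for abelian defect groups at every prime.

**When is $HH^1(B)$ a simple Lie algebra?** Linckelmann and Rubio y Degrassi [LR] answered this for blocks with one simple module. They left open whether that hypothesis is needed.

**Theorem A.** *Let $B$ be a block of a finite group algebra $kG$ with a nontrivial defect group. Then the Batalin–Vilkovisky operator $\Delta\colon HH^1(B)\to HH^0(B)$ is nonzero, and $HH^n(B)\neq0$ for every $n\geq0$.*

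**Theorem B.** *Let $B$ be a block of a finite group algebra $kG$. The Lie algebra $HH^1(B)$ is simple if and only if $B$ is nilpotent with an elementary abelian defect group of order at least $3$.*

Theorem A settles Linckelmann's conjecture at all primes, including $2$, $3$ and $5$, and extends it to all degrees. In degree two it says that every block of positive defect has a nontrivial first-order deformation. Theorem B removes the hypothesis of [LR].

The use of non-Schur elements goes back to [FJL], and their connection with $\Delta$ on blocks is due to [ABR]; see also [An]. Our proof has three further ingredients.

1. Integral cyclic homology carries the non-vanishing of $\Delta$ to all degrees (§2).
2. The non-vanishing of the transpose of $\Delta$ lifts along arbitrary surjections of algebras. This gives a short reduction to quasisimple groups (§4).
3. An argument with maximal tori treats finite reductive groups, bad primes included (§5).

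We use the classification of finite simple groups. The facts needed about particular groups are stated as (L1)–(L4) in §5 and (T1)–(T3) in §6. For standard block theory and fusion systems see [NT] and [Li2].

We write $\Phi(P)$ for the Frattini subgroup and $\exp P$ for the exponent of a $p$-group $P$. We fix a complete discrete valuation ring $\mathcal O$ with residue field $k$, whose fraction field $\mathbb K$ has characteristic zero and is large enough for the groups considered.

## 2. The operator $\Delta$

For a finite-dimensional $k$-algebra $A$, Connes' operator $d\colon HH_0(A)\to HH_1(A)$ is induced by $a\mapsto1\otimes a$. It is natural, compatible with direct products, and Morita invariant [Lo]. Since $HH_0$ preserves surjections,

$$d\ne0\text{ for some quotient algebra of }A\quad\Longrightarrow\quad d\neq0\text{ for }A.\tag{1}$$

Suppose that $A$ has a symmetrising form $s$. If $D$ is a derivation, then $s\circ D$ vanishes on commutators. So there is a unique $\Delta D\in Z(A)$ with
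$$s(D(a))=s(\Delta D\cdot a)\qquad(a\in A).$$
This defines $\Delta\colon HH^1(A)\to Z(A)$, which is the Batalin–Vilkovisky operator up to sign. It is the transpose of $d$ under the duality $HH^n(A)\cong HH_n(A)^*$. For $z\in Z(A)$, the definition gives
$$\Delta(zD)=z\,\Delta D-D(z),$$
and hence
$$\Delta[D,D']=D(\Delta D')-D'(\Delta D)=\Delta(\Delta D\cdot D'-\Delta D'\cdot D).\tag{2}$$

Now let $G$ be a finite group. Call $g\in G$ **good** if some homomorphism $C_G(g)\to\mathbb Z/p$ is nonzero on $g$. Let $u$ be the $p$-part of $g$ and let $R$ be a Sylow $p$-subgroup of $C_G(g)$. The transfer $C_G(g)\to R/\Phi(R)$ sends $u$ to $u^{|C_G(g):R|}$. Therefore
$$g\text{ is good}\iff u\notin\Phi(R).$$

Under the centraliser decomposition $HH^1(kG)=\bigoplus_g\operatorname{Hom}(C_G(g),k)$, the operator $\Delta$ sends a homomorphism $\varphi$ in the summand of $g$ to $\pm\varphi(g)$ times the class sum of $g$ [BKL2]. Thus
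$$I(G):=\Delta(HH^1(kG))$$
is the span of the good class sums. Dually, the kernel of $d$ on $HH_0(kG)$ is spanned by the classes that are not good. For a block $B=kGb$ we have $\Delta(HH^1(B))=I(G)b\subseteq I(G)$.

The main work of the paper is to prove the following.

**Theorem 2.1.** *If $b$ is a block of $kG$ of positive defect, then $I(G)b\neq0$.*

We first deduce Theorems A and B from it.

*Proof of Theorem A.* By Theorem 2.1, $\Delta\neq0$ on $HH^1(B)$. Let $\hat B=\mathcal OG\hat b$ lift $B$.

The cyclic homology $HC_*(\mathcal OG)$ is the circle-equivariant homology of the free loop space of the classifying space of $G$. Under this identification, Connes' exact sequence is the Gysin sequence [Lo, Ch. 7].

The component $X_g$ of the loop space indexed by the class of $g$ is a classifying space for $C_G(g)$, and an orbit of the circle represents $g\in\pi_1(X_g)$. Let $Y_g$ be its homotopy orbit space, with Euler class $t_g\in H^2(Y_g;\mathbb Z)$. Then
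$$HC_*(\mathcal OG)=\bigoplus_gH_*(Y_g;\mathcal O),$$
and the periodicity operator $\sigma$ acts on the summand of $g$ by cap product with $t_g$. In the exact sequence
$$H^1(X_g;\mathbb F_p)\longrightarrow H^0(Y_g;\mathbb F_p)\xrightarrow{\ t_g\ }H^2(Y_g;\mathbb F_p),$$
the first map is evaluation at $g$. Hence *if $g$ is good, then $t_g$ is divisible by $p$.*

Let $\Lambda_m$ be $HC_{2m}(\mathcal OG)$ modulo torsion. Each $X_g$ has the rational homology of a point. So $\Lambda_m$ has a basis $(e_{m,g})_g$ indexed by the conjugacy classes, and $\sigma(e_{m+1,g})$ is a nonzero multiple of $e_{m,g}$. For good $g$ it lies in $p\mathcal Oe_{m,g}$.

Let $M_m$ be the matrix, in this basis, of the projection of $\Lambda_m$ onto its $\hat B$-component. These projections commute with $\sigma$. So the $M_m$ are conjugate to one another by diagonal matrices over $\mathbb K$, and they all have the same principal minors.

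The idempotent $b$ acts nontrivially on $HH_0(kG)/\ker d$. Its matrix there is the reduction of the principal submatrix of $M_0$ indexed by the good classes. A nonzero idempotent matrix is not nilpotent, so it has a nonzero principal minor of positive size. Thus some principal minor of $M_0$ indexed by a nonempty set of good classes is a unit. The same then holds for every $M_m$.

It follows that the $\hat B$-component of $\Lambda_m$ contains a vector with a unit coordinate at a good class. This vector is not in $\sigma(\Lambda_{m+1})$. The exact sequence
$$HC_{2m+2}(\hat B)\xrightarrow{\ \sigma\ }HC_{2m}(\hat B)\longrightarrow HH_{2m+1}(\hat B)$$
now shows that $HH_{2m+1}(\hat B)\neq0$ for every $m\geq0$. This is a finitely generated torsion $\mathcal O$-module. By the universal coefficient theorem, both $HH_{2m+1}(B)$ and $HH_{2m+2}(B)$ are nonzero. Duality finishes the proof, degree zero being clear. ∎

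*Proof of Theorem B.* The theorem holds for blocks with one simple module by [LR], and nilpotent blocks have one simple module. So assume that $\mathcal L=HH^1(B)$ is simple. We must show that the number $l(B)$ of simple modules is $1$. The block has positive defect, so $\Delta\neq0$.

The Lie algebra $\mathcal L$ acts by derivations on the local algebra $Z=Z(B)$. Let $J$ be the radical of $Z$, and let $\mathfrak a$ be the largest $\mathcal L$-stable ideal of $Z$ contained in $J$. The formula $[D,zD']=D(z)D'+z[D,D']$ shows that $\mathfrak a\mathcal L$ is a Lie ideal. It is proper by Nakayama's lemma, so $\mathfrak a\mathcal L=0$.

Suppose that $\mathfrak a=J$. Then $D(Z)\subseteq J$ for all $D\in\mathcal L$. Since $\mathcal L=[\mathcal L,\mathcal L]$, the first equality in (2) gives $\Delta(\mathcal L)\subseteq J$. The second equality and $J\mathcal L=0$ then give $\Delta=0$, a contradiction.

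Hence $D(z)$ is a unit for some derivation $D$ and some $z\in J$. For $a\in\mathfrak a$ the derivation $aD$ is inner, so $aD(z)=0$ and $a=0$. Thus $Z$ has no proper nonzero ideal stable under all derivations. By Harper's theorem [Ha],
$$Z\cong k[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$$
for some $n$. In particular, the socle of $Z$ is one-dimensional. This socle contains the Reynolds ideal $Z\cap\operatorname{soc}(B)$, which has dimension $l(B)$. Therefore $l(B)=1$. ∎

## 3. Local criteria

We consider two conditions on a block $b$ of $kG$.

- **(Loc)** There is a $b$-Brauer element $(u,e)$ such that $u\notin\Phi(Q)$, where $Q$ is a defect group of the block $e$ of $kC_G(u)$.
- **(Inv)** Some nonzero element of $I(G)b$ is fixed by every automorphism of $G$ that fixes $b$.

Let $\mathcal F$ be the fusion system of $b$ on a defect group $P$. Up to conjugacy, the pairs $(u,Q)$ arising from $b$-Brauer elements are the pairs $(v,C_P(v))$ with $v$ fully centralised. For such $v$ and any $\mathcal F$-conjugate $v'$, some morphism $C_P(v')\to C_P(v)$ sends $v'$ to $v$. So (Loc) is equivalent to the following statement:

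$$\text{some }\mathcal F\text{-class consists of elements }v\text{ with }v\notin\Phi(C_P(v)).\tag{3}$$

In particular, (Loc) depends only on $\mathcal F$, and it is unaffected by inflating a block along a central $p'$-extension.

For $x=\sum x(g)g\in Z(kG)$ and a $p$-element $u$ with centraliser $C$, put
$$x_u=\sum_{y\in C,\ y\ p\text{-regular}}x(uy)\,y.$$
The map $x\mapsto(x_u)_u$ identifies $Z(kG)$ with the $G$-equivariant families in which each $x_u$ is a linear combination of $p$-regular class sums of $C_G(u)$. Block idempotents are supported on $p$-regular elements. By Brauer's second main theorem, multiplication by a block idempotent preserves the span of the class sums in each $p$-section. Hence
$$(xb)_u=x_u\operatorname{Br}_u(b).\tag{4}$$

Let $\mathfrak J_u(C)$ be the sum of the ideals $\operatorname{Tr}_R^C((kC)^R)$ of $Z(kC)$, over the $p$-subgroups $R\le C$ with $u\in R\setminus\Phi(R)$. It is spanned by the class sums of $C$ whose defect groups $R$ satisfy $u\notin\Phi(R)$. Thus
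$$x\in I(G)\iff x_u\in\mathfrak J_u(C_G(u))\text{ for all }u.\tag{5}$$

**Lemma 3.1.** *(Loc) implies (Inv).*

*Proof.* Let $x_u$ be the sum of all blocks $e$ such that $(u,e)$ is as in (Loc). This defines a nonzero $x\in Z(kG)$ fixed by all automorphisms that fix $b$. A block $e$ of $kC$ with defect group $Q$ lies in $\operatorname{Tr}_Q^C((kC)^Q)$. So $x\in I(G)$ by (5), and $xb=x$ by (4). ∎

**Lemma 3.2.** *Let $N\trianglelefteq G$ contain the defect groups of $b$, and let $c$ be a block of $kN$ covered by $b$.*

*(a) If $x\in I(N)$ is $G$-invariant and $xc\neq0$, then $0\neq xb\in I(G)b$.*

*(b) If $c$ satisfies (Loc), then so does $b$.*

*Proof.* (a) The $kNc$-module $c\,kGb$ is projective and has every simple $kNc$-module as a quotient. It is therefore faithful, and $xb\neq0$.

We check (5) for $xb$. If $u\notin N$, then $x_u=0$. Otherwise put $C=C_G(u)$ and $M=C_N(u)$. All blocks occurring in $\operatorname{Br}_u(b)$ have their defect groups in $M$, so $\operatorname{Br}_u(b)=\operatorname{Tr}_M^C(a)$ for some $a\in(kC)^M$. The element $x_u$ is $C$-invariant and lies in $\mathfrak J_u(M)$. By transitivity of traces,
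$$(xb)_u=\operatorname{Tr}_M^C(x_ua)\in\mathfrak J_u(C).$$

(b) Take the element constructed in Lemma 3.1 for $c$, and let $x$ be the sum of its distinct $G$-conjugates. They lie in distinct blocks of $kN$, so $xc\neq0$. By (a) and (4), $x_u\operatorname{Br}_u(b)\neq0$ for some $u$.

So there is a $b$-Brauer element $(u,f)$ such that $f$ covers a block of $kC_N(u)$ with a defect group $Q$ satisfying $u\notin\Phi(Q)$. The defect groups of $f$ lie in $C_N(u)$, so $Q$ is one of them. ∎

**Lemma 3.3.** *A block $b$ of $kG$ with defect group $P\ne1$ satisfies (Loc) in each of the following cases.*

*(a) $P$ contains a good element of $G$.*

*(b) $\exp\Phi(P)<\exp P$. This holds if $P$ is abelian, and also if $p=2$ and $\Phi(P)$ is abelian.*

*(c) $P$ has an abelian subgroup of index $p$, and $\exp P\geq p^2$.*

*(d) $P\not\le[G,G]$.*

*(e) The image of $b$ in $k[G/Z]$ satisfies (Loc), for some central $p$-subgroup $Z$.*

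*(f) $G=G_1\times G_2$, $b=b_1\otimes b_2$, and $b_1$ satisfies (Loc).*

*Proof.* Except in (c), we use (3). In (a), take the class of the good element. In (b), take a class of elements of maximal order; for $p=2$, note that $\Phi(P)$ is generated by squares. In (d), let $\bar P$ be the image of $P$ in $G/[G,G]$, and take the class of an element with image outside $\Phi(\bar P)$. In (e), the quotient block has fusion system $\mathcal F/Z$, and we take any class lying over a class as in (3). Part (f) is immediate.

For (c), take a $b$-Brauer element $(u,e)$ with $|u|=\exp P$, and let $Q$ be a defect group of $e$. If $Q$ is abelian, then $u\notin\Phi(Q)$. Otherwise $Q$ has an abelian subgroup $A$ of index $p$.

The transfer $V\colon Q\to A$ satisfies $V(x)=x^p$ for $x\notin A$, and these elements generate $Q$. Hence $\exp V(Q)\le|u|/p$ and $\exp V(\Phi(Q))\le|u|/p^2$. But $u$ is central, so $V(u)=u^p$ has order $|u|/p$. Thus $u\notin\Phi(Q)$. ∎

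In particular, (Loc) holds if $p=2$ and $1<|P|\le16$. For odd $p$ it holds if $1<|P|\le p^3$, unless $P$ is extraspecial of exponent $p$. That case needs a different argument.

**Lemma 3.4.** *Let $p$ be odd, and let $b$ be a block of $kG$ whose defect group $P$ is extraspecial of order $p^3$ and exponent $p$. Suppose that $b$ is principal, or that every automorphism of $G$ is inner. Then $b$ satisfies (Inv).*

*Proof.* We may assume that (Loc) fails. Noncentral elements of $P$ have elementary abelian centralisers. So by (3), every element of $P$ is $\mathcal F$-conjugate into $Z(P)=\langle z\rangle$. By Alperin's fusion theorem, every subgroup $V$ of order $p^2$ is then essential, and $\operatorname{Aut}_{\mathcal F}(V)$ contains $SL_2(p)$.

The automorphism $-1$ of $V$ extends to some $\tau_V\in\operatorname{Aut}_{\mathcal F}(P)$. Since $\tau_V$ inverts $z$, it has determinant $-1$ on $P/Z(P)$. It therefore acts there as a reflection with $(-1)$-eigenspace $V/Z(P)$. For $V\neq V'$, the product $\tau_V\tau_{V'}$ fixes $z$ and acts nontrivially on $P/Z(P)$.

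Put $C=C_G(z)$, and let $(z,e)$ be the $b$-Brauer element with fusion system $C_{\mathcal F}(z)$. The image $\bar e$ of $e$ in $k[C/\langle z\rangle]$ has defect group $C_p\times C_p$. Its inertial quotient is a nontrivial $p'$-subgroup of $SL_2(p)$, and so acts freely on the nonzero vectors. Thus $\bar e$ is not nilpotent, while the blocks in all its nontrivial Brauer pairs are nilpotent.

Puig and Watanabe [PW] proved that a block with abelian defect groups is nilpotent if the blocks in all its Brauer pairs have one simple module. Hence $l(e)=l(\bar e)\geq2$.

Let $U$ be $e$ times the span of the $p$-regular class sums of $C$. Then $\dim U=l(e)$. The group $P$ occurs exactly once as a lower defect group of $e$ for the $p$-regular classes [NT, Ch. 5], so $U_0=U\cap\ker\operatorname{Br}_P$ has codimension one in $U$. The class sums occurring in elements of $U_0$ have defect groups conjugate to proper subgroups of $P$. These are elementary abelian, so $U_0\subseteq\mathfrak J_z(C)$.

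Let $\Gamma$ be the stabiliser of $(z,e)$ in $\operatorname{Aut}(G)$. We claim that $\dim U^\Gamma\geq2$. If all automorphisms are inner, then $\Gamma$ acts trivially on $U$. If $b$ is principal, then so is $e$. In that case $\Gamma$ fixes the trivial Brauer character, and so has at least two orbits on $\operatorname{IBr}(e)$. Let $\hat U$ be the analogue of $U$ over $\mathcal O$. Since $\mathbb K\otimes\hat U$ is the permutation module on $\operatorname{IBr}(e)$, the pure sublattice $\hat U^\Gamma$ has rank at least two. The claim follows by reduction.

Choose $0\neq y\in U_0^\Gamma$. For $\gamma\in\operatorname{Aut}(G)$ fixing $b$, attach $\gamma(y)$ to the Brauer element $(\gamma(z),\gamma(e))$. Attach $0$ to all other Brauer elements. Let $x_u$ be the sum of the elements attached to the Brauer elements with first entry $u$. By (4) and (5), the resulting $x\in Z(kG)$ is as required in (Inv). ∎

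## 4. Reduction to quasisimple groups

In §§5–6 we prove the following.

**Theorem 4.1.** *Let $L$ be a finite quasisimple group with $p\nmid|Z(L)|$. Every block of $kL$ of positive defect satisfies (Inv).*

*Proof of Theorem 2.1, assuming Theorem 4.1.* Put $Z=O_{p'}(Z(G))$, and let $B=kGb$ be a counterexample with $|G:Z|$ minimal. Let $P$ be a defect group, and let $N/Z$ be a minimal normal subgroup of $G/Z$.

We first show that $P\le N$. By Clifford theory, $kG/J(kN)kG$ is Morita equivalent to a product of twisted group algebras of subgroups $H$ of $G/N$. Each of these is a direct factor of the group algebra of a central $p'$-extension of $H$. Since $|H|<|G:Z|$, minimality shows that every non-simple block of $kG/J(kN)kG$ has $d\neq0$. As $d=0$ for $B$, statement (1) implies that $B/J(kN)B$ is semisimple.

Let $V$ be a simple $B$-module. The module $b\operatorname{Ind}_N^G\operatorname{Res}_N^GV$ is annihilated by $J(kN)$, so it is semisimple. It maps onto $V$, so $V$ is a direct summand. Thus every simple $B$-module is relatively $N$-projective. A simple $B$-module of height zero has vertex $P$, and therefore $P\le N$.

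By Lemmas 3.1 and 3.3(b), $P$ is nonabelian. So $N/Z$ is nonabelian, and $N=ZL_1\cdots L_t$ is a central product. Here the $L_i$ are quasisimple with $p'$-centres, and $G$ permutes them.

Let $c$ be a block of $kN$ covered by $b$, and let $c_i$ be the block of $kL_i$ covered by $c$. Then $kNc\cong\bigotimes_ikL_ic_i$. Since $c$ has positive defect, we may assume that $c_1$ does.

Choose $x_1\in I(L_1)c_1$ as in (Inv). Let $G_1$ be the stabiliser of $(L_1,c_1)$ in $G$, and put $x=\operatorname{Tr}_{G_1}^G(x_1)$. Good classes of $L_i$ are good classes of $N$, so $x$ is a $G$-invariant element of $I(N)$. In the tensor product,
$$xc=x_1\otimes1+1\otimes x'\qquad\text{for some }x'\in\textstyle\bigotimes_{i>1}kL_ic_i.$$
The element $x_1$ is nonzero and supported on $p$-singular elements, so it is not a scalar multiple of $c_1$. Hence $xc\neq0$. Lemma 3.2(a) gives $I(G)b\neq0$, a contradiction. ∎

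## 5. Finite reductive groups in non-defining characteristic

In this section, $\mathbf G$ is a connected reductive group and $F$ is a Frobenius endomorphism defining an $\mathbb F_q$-structure, with $p\nmid q$. Suzuki and Ree groups are left to §6.

**Theorem 5.1.** *Suppose that $[\mathbf G,\mathbf G]$ is simply connected, and let $Z\le Z(\mathbf G)^F$ be a $p$-subgroup. Every block of $\mathbf G^F/Z$ of positive defect satisfies (Loc).*

A sign $\epsilon=\pm1$ distinguishes untwisted from twisted forms, so that $SL_n^{-1}=SU_n$. We write $\mu_n$ for the group of $n$-th roots of unity in $\overline{\mathbb F}_q$. A subscript $p$ denotes the $p$-part of an integer or of a finite abelian group.

Let $\mathbf H$ be connected reductive with Frobenius endomorphism $F$. Write $\pi\colon\prod_i\mathbf H_i\to[\mathbf H,\mathbf H]$ for the simply connected cover, where each $\mathbf H_i$ is the product of one $F$-orbit of simple components. We call the groups $\mathbf H_i^F$ the **factors** of $\mathbf H$. A factor is a group of Lie type over $\mathbb F_r$, where $r=q^j$ and $j$ is the length of the orbit.

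Each block of $\mathbf G^F$ is labelled by a semisimple $p'$-element $s$ of the dual group. It is **isolated** if the connected centraliser of $s$ lies in no proper Levi subgroup. We use the following known results.

**(L1)** [BDR, Theorems 1.1 and 7.7]. If $b$ is not isolated, then a defect group of $b$ is also a defect group of a block of $\mathbf L^F$, for some proper $F$-stable Levi subgroup $\mathbf L$. If moreover the $p'$-part of $Z(\mathbf G)/Z^\circ(\mathbf G)$ is cyclic, then $b$ has the same fusion system, on this defect group, as a block of a subgroup $N\le\mathbf G^F$ in which $\mathbf L^F$ is normal of $p'$-index. (The first assertion follows from the case of connected centre by a regular embedding.)

**(L2)** [FS], [CE, Chs. 17 and 21]. Suppose that all factors of $\mathbf G$ are of the form $SL_n^\epsilon(r)$ with $p\mid r-\epsilon$, or that $p=2$ and all factors are classical groups (excluding ${}^3D_4$). Then isolated $p'$-elements of the dual group are central, and the only unipotent block is the principal one. So isolated blocks have Sylow defect groups.

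**(L3)** [En], [KM, Theorem 1.2 and §4]. Let $\mathbf G^F=E_6^\epsilon(q)$ be simply connected, with $p=3$ dividing $q-\epsilon$. Let $\mathbf T$ be a maximal torus on which $F$ acts as $t\mapsto t^{\epsilon q}$. Let $\mathbf S\le\mathbf T$ be the centre of a Levi subgroup of type $D_4$; it is a two-dimensional torus. Up to conjugacy, a defect group of an isolated block either contains $\mathbf T^F_3$, or contains $\mathbf S^F_3$ with index $3$.

**(L4)** [En], [KM], [Ru]. The isolated $2$-blocks of the simply connected group $E_7(q)$ are:

- the principal block;
- a block whose defect group is a Sylow $2$-subgroup of a subsystem subgroup $SL_6^\epsilon(q)\circ SL_3^\epsilon(q)$;
- two further unipotent blocks, whose counterparts in the adjoint group have dihedral defect groups.

We will use several times that $SL_5^\epsilon(r)$, for odd $r$, has centre of odd order and contains an element of order $(r^4-1)_2$.

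### Two lemmas

The first lemma severely restricts how a central element of maximal order can lie in the Frattini subgroup of a defect group.

**Lemma 5.2.** *Let $\mathbf C$ be connected reductive with Frobenius endomorphism $F$, and let $Q$ be a defect group of a block of $\mathbf C^F$. Let $Z\le Z(\mathbf C)^F_p$ and $u\in Z(\mathbf C)^F_p$, and use bars for images modulo $Z$. Suppose that*
$$|\bar u|=\exp\bar Q=p^m>1\qquad\text{and}\qquad\bar u\in\Phi(\bar Q).$$
*Then there are an $F$-stable connected reductive subgroup $\mathbf H$, normal in a Levi subgroup of $\mathbf C$, and an isolated block of $\mathbf H^F$ with a defect group $R\le Q$, such that $\bar u\in\Phi(\bar R)$ and one of the following holds.*

*(i) $p=2$, $m\ge2$, and $\mathbf H$ has a factor $E_7(r)$.*

*(ii) $p=3$, and $\mathbf H$ has a factor $E_6^\epsilon(r)$ with $3\mid r-\epsilon$.*

*(iii) $p$ is odd, $m=1$, $R$ is a Sylow $p$-subgroup of $\mathbf H^F$, and $\mathbf H$ has a factor $SL_p^\epsilon(r)$ with $p\mid r-\epsilon$.*

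*Proof.* If $p=2$, then $m\geq2$, since a group of exponent $2$ has trivial Frattini subgroup.

Start with $\mathbf H=\mathbf C$ and $R=Q$, and apply the following two steps for as long as possible. Each lowers $\dim\mathbf H$ and preserves the conditions $\langle u\rangle Z\le R\le Q$ and $\bar u\in\Phi(\bar R)$.

1. If the block is not isolated, replace $\mathbf H$ by a proper Levi subgroup using (L1).
2. Suppose that $p\nmid|Z(\mathbf H_i)^F|$ for some $i$. Put $\mathbf H'=Z^\circ(\mathbf H)\prod_{l\neq i}\pi(\mathbf H_l)$. The kernel of $\mathbf H_i\times\mathbf H'\to\mathbf H$ embeds $F$-equivariantly in $Z(\mathbf H_i)$. By Lang's theorem, the induced map on fixed points has kernel and cokernel of order prime to $p$. Hence $R=R_i\times R'$, where $R'$ is a defect group of a block of $\mathbf H'^F$ and contains $\langle u\rangle Z$. Replace $(\mathbf H,R)$ by $(\mathbf H',R')$.

At the end the block is isolated, and $p$ divides $|Z(\mathbf H_i)^F|$ for all $i$. Assume that neither (i) nor (ii) holds. Then (L2) applies, and $R$ is a Sylow $p$-subgroup of $\mathbf H^F$.

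Choose arbitrary $F$-stable maximal tori $\mathbf T_i\le\mathbf H_i$, and put $\mathbf T=Z^\circ(\mathbf H)\pi(\prod\mathbf T_i)$. By Lang's theorem, inclusion induces an isomorphism of abelian groups
$$\mathbf T^F\big/\pi\big(\textstyle\prod\mathbf T_i^F\big)\ \cong\ \mathbf H^F\big/\pi\big(\prod\mathbf H_i^F\big).$$
Since $u\in\Phi(R)Z$, we can therefore write
$$u=x^pzh,\qquad x\in\mathbf T^F_p,\quad z\in Z,\quad h\in\pi\big(\textstyle\prod\mathbf T_i^F\big)_p.$$
The element $x$ is conjugate into $R$, so $\bar x^p$ has order less than $p^m$. Thus $\bar h$ has order $p^m$.

The tori were arbitrary, so there is an index $i$ with the following property:

$(*)$ For every $F$-stable maximal torus $\mathbf T_i\le\mathbf H_i$, the group $\mathbf T_i^F$ has an element of order $p^m$.

On the other hand, $\mathbf H_i^F/Z(\mathbf H_i)^F$ is a section of $\mathbf H^F/Z$, so it has no element of order $p^{m+1}$. We go through the possible factors $\mathbf H_i^F$.

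- *$p=2$, of type $A_1$, $B_n$, $C_n$, $D_4$ or ${}^2D_4$.* In the untwisted cases there are maximal tori $(C_{r-1})^{n}$ and $(C_{r+1})^{n}$, where $n$ is the rank. In type ${}^2D_4$ there is one of order $r^4+1$. So $(*)$ gives $m=1$, a contradiction.
- *$p=2$, of type $D_n$ or ${}^2D_n$ with $n\geq5$.* A maximally split torus has exponent dividing $r^2-1$, so $2^m\le(r^2-1)_2$. A subgroup $SL_5^{\epsilon}(r)$ provides an element of order $(r^4-1)_2$ modulo the centre, a contradiction.
- *$SL_n^\epsilon(r)$ with $p\mid(n,r-\epsilon)$ and $n>p$.* A torus of order $r^{n-1}-\epsilon^{n-1}$ gives $p^m\le(r-\epsilon)_p$. Since $n\geq p+2$, the group $GL_p^\epsilon(r)$ embeds in $PSL_n^\epsilon(r)$. It has an element of order $(r^p-\epsilon^p)_p>(r-\epsilon)_p$, a contradiction.
- *$SL_p^\epsilon(r)$ with $p$ odd and $p\mid r-\epsilon$.* There is a torus of order $(r^p-\epsilon)/(r-\epsilon)$, whose $p$-part is $p$. So $m=1$, and (iii) holds. ∎

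Recall that centralisers of semisimple elements in a simply connected group are connected.

**Lemma 5.3.** *Let $p$ be odd, and let $\mathbf G$ be simple and simply connected. Let $t\neq1$ and $t'$ be $p$-elements of $\overline{\mathbb F}_q^\times$, and put $v=\alpha^\vee(t)\beta^\vee(t')$ for roots $\alpha,\beta$. Assume either that $t'=1$ and $\alpha$ is not a short root of $G_2$, or that $\mathbf G$ is simply laced and $\alpha\perp\beta$.*

*If $t'\neq t^{\pm1}$, then $\alpha$ extends to a character of $C_{\mathbf G}(v)$, with value $t^2$ at $v$. If $t'=t^{\pm1}$, then $\alpha\pm\beta$ extends, with value $t^4$ at $v$.*

*Proof.* Let $\gamma$ be a root of $C_{\mathbf G}(v)$, and put $i=\langle\gamma,\alpha^\vee\rangle$ and $j=\langle\gamma,\beta^\vee\rangle$. Then $t^it'^j=1$ and $|i|\le2$. Under the second assumption we also have $i^2+j^2\le4$.

Since $p$ is odd, this forces $i=0$ if $t'\neq t^{\pm1}$, and $i\pm j=0$ if $t'=t^{\pm1}$. So the stated character of the maximal torus is orthogonal to all coroots of $C_{\mathbf G}(v)$, and it extends. ∎

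### Proof of Theorem 5.1

We use induction on $\dim\mathbf G$. By Lemmas 3.3(d) and 3.2(b), we may replace $\mathbf G$ by $[\mathbf G,\mathbf G]$. If the defect group is central, Lemma 3.3(b) applies. Otherwise Lemma 3.3(e) lets us take $Z=Z(\mathbf G)^F_p$, and Lemma 3.3(f) lets us pass to one factor.

So we may assume that $\mathbf G$ is simple and simply connected, and that $Z=Z(\mathbf G)^F_p$. Put $G=\mathbf G^F$. Let $b$ be the block of $G$ lifting the given block of $G/Z$, and let $P$ be a defect group of $b$.

**Case I: $Z=1$.** Take a $b$-Brauer element $(u,e)$ with $|u|=\exp P$, and let $Q$ be a defect group of $e$. We may assume that $u\in\Phi(Q)$. Apply Lemma 5.2 to $\mathbf C=C_{\mathbf G}(u)$, which is a proper subgroup of $\mathbf G$.

*Outcome (i).* Here $\mathbf G$ has type $E_8$. Since $|u|\geq4$, the group $\mathbf C$ is a Levi subgroup of type $E_7$, and $|u|$ divides $q-1$ or $q+1$.

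The group $R\cap E_7(q)$ is a defect group of an isolated block of $E_7(q)$. It has no element of order $(q^4-1)_2$, so that block is of the last kind in (L4). Then $R$ modulo a central subgroup embeds in a dihedral group. Hence $\Phi(R)$ is central-by-cyclic, and so abelian. Being generated by squares, it has exponent less than $|u|$. This contradicts $u\in\Phi(R)$.

*Outcome (ii).* Here $\mathbf G$ has type $E_7$ or $E_8$. By (L3), a conjugate of $P$ contains $\mathbf S^F_3$. The torus $\mathbf S$ has a cocharacter $\lambda=\alpha^\vee+\beta^\vee$ with $\alpha\perp\beta$. Indeed, in the usual coordinates for $D_4\subset D_5\subset E_6$, take $2e_5=(e_5+e_4)+(e_5-e_4)$.

Let $\zeta$ generate $(\mu_{q-\epsilon})_3$, and put $v=\lambda(\zeta)\in\mathbf S^F_3$. By Lemma 5.3, $\chi=\alpha+\beta$ is a character of $C_{\mathbf G}(v)$ with $\chi(v)=\zeta^4$. The map $F$ multiplies $\lambda$ by $\epsilon q$, and hence does the same to $\chi$. So $\chi(C_G(v))\le\mu_{q-\epsilon}$. Since $\zeta^4$ is not a cube in this group, $v$ is good. Lemma 3.3(a) applies.

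*Outcome (iii).* Here $P$ has exponent $p$. Write $r=q^j$, and let $t$ generate $(\mu_{r-\epsilon})_p$. The element $\operatorname{diag}(t,t^{-1},1,\dots,1)$ of $SL_p^\epsilon(r)$ has order $|t|$ modulo the centre. So $|t|=p$, which forces $p\nmid j$.

The image $v\in\mathbf H^F$ of this element is conjugate into $P$. It has the form
$$v=\alpha_1^\vee(t_1)\cdots\alpha_j^\vee(t_j),$$
where each $t_i$ has order $p$ and the $\alpha_i$ lie in distinct components of a subsystem $jA_{p-1}$. In a group of exponent $p$, the Frattini subgroup is the derived subgroup. So to prove (Loc), it suffices to find a character of $C_{\mathbf G}(v)$ that is nontrivial on $v$.

Suppose that the root system of $\mathbf G$ is classical. On the natural module, $v$ has exactly $2j$ or $4j$ eigenvalues different from $1$, counted with multiplicity. One of them therefore has multiplicity prime to $p$. The determinant on its eigenspace is a character as required.

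Suppose that the root system is exceptional. The subsystem $jA_{p-1}$ is a parabolic subsystem of the root system of $\mathbf C$, so its diagram is a proper subdiagram of the extended Dynkin diagram of $\mathbf G$. This excludes $4A_2$. Together with $p\nmid j$ and $j(p-1)\le8$, it gives $j\le2$. In type $F_4$ we have $j=1$, because $F$ preserves root lengths. In type $G_2$ we have $j=1$, and the subsystem is long. Lemma 5.3 now supplies the character.

**Case II: $Z\neq1$.** The $p'$-part of $Z(\mathbf G)$ is cyclic. If $b$ is not isolated, then (L1), the induction hypothesis for $\mathbf L^F/Z$, and Lemma 3.2(b) for $\mathbf L^F/Z\trianglelefteq N/Z$ give (Loc). So assume that $b$ is isolated.

*Classical types.* By (L2), $P$ is a Sylow subgroup. The Sylow $2$-subgroups of $PSL_2(q)$ are dihedral, and the Sylow $3$-subgroups of $PSL_3^\epsilon(q)$ are abelian when $(q-\epsilon)_3=3$. Lemma 3.3(b) covers these groups.

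In the other cases we find a good $p$-element of $G/Z(\mathbf G)^F$. We specify an element $v$ of the matrix group $SL_n^\epsilon(q)$, $Sp_{2n}(q)$ or $\Omega_n^{(\pm)}(q)$ that is conjugate to no other scalar multiple of itself. Its centraliser then maps onto the centraliser of its projective image. We also give a homomorphism from the centraliser of $v$ to a cyclic group, under which scalars become $p$-th powers and $v$ does not.

- *$SL_n^\epsilon(q)$, $p$ odd.* Let $\zeta$ generate $(\mu_{q-\epsilon})_p$, and take $v=\operatorname{diag}(\zeta,\zeta^{-1},1,\dots,1)$. Use the ratio of the first two diagonal entries, with values in $\mu_{q-\epsilon}$.
- *$SL_n^\epsilon(q)$, $p=2$, $n\geq4$.* Let $\eta$ have order $(q^2-1)_2$. Take $v$ with eigenvalues $\eta,\eta^{\epsilon q},\eta^{-1-\epsilon q},1,\dots,1$. A nontrivial scalar in $\mu_{q-\epsilon}$ preserving this list must interchange the first two entries, so it is $-1$ and $\eta^{\epsilon q}=-\eta$. But then $1$ is an eigenvalue and $-1$ is not, so there is no such scalar. Use the action on the $\eta$-eigenline, with values in $\mu_{q^2-1}$.
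- *$Sp_{2n}(q)$ with $n\geq2$, or $\Omega_n^{(\pm)}(q)$ with $n\geq7$; here $p=2$.* Choose $\delta=\pm1$ with $4\mid q-\delta$, and let $\zeta$ generate $(\mu_{q-\delta})_2$. In the symplectic case take eigenvalues $\zeta,\zeta^{-1},1,\dots,1$. In the orthogonal case take $\zeta,\zeta^{-1},-1,-1,1,\dots,1$, and choose the discriminant of the $(-1)$-eigenspace so that the spinor norm is trivial. The multiplicities of $1$ and $-1$ differ, so $v$ is not conjugate to $-v$. Use the action on the $\zeta$-eigenline, with values in $\mu_{q-\delta}$.

*Type $E_6$, $p=3$.* We use (L3). Suppose first that $\mathbf T^F_3\le P$. Take $v=\alpha^\vee(\zeta)$, where $\zeta$ generates $(\mu_{q-\epsilon})_3$. On a $27$-dimensional module, $v$ has eigenvalue $1$ with multiplicity $15$, and $Z$ acts faithfully by scalars. So $v$ is not conjugate to $vz$ for $1\neq z\in Z$. By Lemma 5.3, $\alpha$ defines a homomorphism $C_G(v)/Z\to\mu_{q-\epsilon}$ with value $\zeta^2$ at $v$. Hence $vZ$ is good in $G/Z$.

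Otherwise $P/Z$ has the abelian subgroup $\mathbf S^F_3/Z$ of index $3$. It has order $9$ if $(q-\epsilon)_3=3$, and exponent at least $9$ if not. Apply Lemma 3.3(b) or (c).

*Type $E_7$, $p=2$.* We use (L4). For the two non-principal unipotent blocks, $P/Z$ embeds in a dihedral group, and Lemma 3.3(b) applies.

Suppose that $P$ is a Sylow subgroup of $SL_6^\epsilon(q)\circ SL_3^\epsilon(q)$. Then $P$ embeds in $(GL_2^\epsilon(q)\wr C_2)\times GL_2^\epsilon(q)^2$. So $\Phi(P)$ embeds in $GL_2^\epsilon(q)^4$, and has exponent at most $(q^2-1)_2$. The subgroup $SL_5^\epsilon(q)$ gives an element of order $(q^4-1)_2$ in $P/Z$. Again Lemma 3.3(b) applies.

Finally, let $b$ be principal. The finite maximal torus of type $w$ has exponent dividing $f(q)$, where $f$ is the minimal polynomial of $w$ on the cocharacter lattice. This is a product of distinct cyclotomic polynomials, of total degree at most $7$. Only cyclotomic polynomials of $2$-power index take even values at $q$, and $f$ omits at least one factor of $X^8-1$. Hence $\exp P\le(q^4-1)_2$.

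Choose $\delta=\pm1$ with $4\mid q-\delta$, and choose $\theta$ of order $(q^4-1)_2\geq16$. In a subsystem subgroup $SL_5^\delta(q)$, take $u$ with eigenvalues $\theta\xi$ for $\xi\in\mu_4$, together with $-\theta^{-4}$. Then $uZ$ has order $(q^4-1)_2=\exp(P/Z)$.

Let $W$ be the natural module of $SL_5$. The $56$-dimensional module of $\mathbf G$ restricts to $SL_5$ with the weights of
$$(W\oplus W^*)^{3}\oplus\Lambda^2W\oplus\Lambda^2W^*\oplus\mathbf 1^{6}.$$
So $1$ is an eigenvalue of $u$ on this module and $-1$ is not. The generator $z$ of $Z$ acts as $-1$. Thus $u$ is not conjugate to $uz$, and $C_{G/Z}(uZ)=C_G(u)/Z$.

If $uZ$ were not good, Lemma 5.2 would apply to a Sylow $2$-subgroup of $C_G(u)$. It would produce a factor of type $E_7$ inside the proper subgroup $C_{\mathbf G}(u)$, which is impossible. So $uZ$ is good, and Lemma 3.3(a) completes the proof. ∎

## 6. Proof of Theorem 4.1

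Let $b$ be a block of $kL$ with defect group $P\neq1$, and put $S=L/Z(L)$. We identify $P$ with its image in $S$. By Lemma 3.1, it suffices to prove (Loc) or to apply Lemma 3.4.

Since $Z(L)$ is a $p'$-group, good $p$-elements of $S$ lift to good $p$-elements of $L$. Also, since $b$ has a $p$-regular defect class, $P$ is a Sylow $p$-subgroup of $C_S(y)$ for some $p'$-element $y$.

Groups isomorphic to an alternating group are treated as alternating. We regard $G_2(2)'$, ${}^2G_2(3)'$, $PSL_3(2)$ and $PSU_4(2)$ as $PSU_3(3)$, $PSL_2(8)$, $PSL_2(7)$ and $PSp_4(3)$ respectively.

### Alternating groups

Let $S=A_n$. The centraliser of $y$ in the symmetric group $\Sigma_n$ is a product of groups $C_i\wr\Sigma_{m_i}$ with $p\nmid i$. Its Sylow $p$-subgroup $\tilde P$ is therefore a product of groups $W_j$ with $j\geq1$, where $W_j$ is a Sylow $p$-subgroup of $\Sigma_{p^j}$.

The group $W_j=W_{j-1}\wr C_p$ has exponent $p^j$, and its Frattini subgroup lies in the base group. So $\exp\Phi(\tilde P)<\exp\tilde P$. For odd $p$ we have $P=\tilde P$, and Lemma 3.3(b) applies.

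For $p=2$, the group $P$ is the kernel of the product of the sign characters of the factors $W_j$. If there are at least two factors, then $\exp P=\exp\tilde P$, and Lemma 3.3(b) applies again.

Otherwise $P$ is the even part $W_j^+$ of $W_j$, with $j\geq2$. It contains a product of two cycles of length $2^{j-1}$. All squares of elements of $P$ lie in $W_{j-1}^+\times W_{j-1}^+$. This group has no element of order $2^{j-1}$, because a cycle of that length is odd. So $\exp\Phi(P)<\exp P$.

### Groups of Lie type

*Defining characteristic, with $S\neq{}^2F_4(2)'$.* Here $L$ is a central quotient of $\mathbf G^F$, with $\mathbf G$ simply connected and $F$ a Steinberg endomorphism. The defect group is a Sylow subgroup $\mathbf U^F$, where $\mathbf U$ is the unipotent radical of an $F$-stable Borel subgroup [CE, Theorem 6.18].

The group $\mathbf U^F$ contains regular unipotent elements. None of them lies in the subgroup generated by the non-simple positive root subgroups, and that subgroup contains $\Phi(\mathbf U^F)$. So (3) holds. Compare [FJL] and [ABR].

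*Suzuki and Ree groups, and ${}^2F_4(2)'$, in non-defining characteristic.* The Sylow $p$-subgroups are abelian unless $p=3$ and $S={}^2F_4(q)'$. In that case $L=S$. All elements of order $3$ are conjugate, with centraliser $SU_3(q)$, or $3^{1+2}{:}4$ if $q=2$; see [GLS].

Thus a Sylow $3$-subgroup has an abelian subgroup of rank two and index three. Lemma 3.3(b) or (c) applies unless $P$ is extraspecial of order $27$ and exponent $3$. By (L1) and (L2), only the principal $3$-block of $SU_3(q)$ has nonabelian defect groups, and $3^{1+2}{:}4$ has only one block. So in the remaining case $b$ is principal, by Brauer's third main theorem applied to the centraliser of $Z(P)$. Lemma 3.4 applies.

*Other groups in non-defining characteristic.* Theorem 5.1 applies unless $S$ has an exceptional Schur multiplier.

### The remaining groups

It remains to treat the sporadic groups, the group ${}^2F_4(2)'$ for $p=2$, and the following groups in non-defining characteristic:
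$$PSL_3(4),\ PSU_4(3),\ PSU_6(2),\ Sp_6(2),\ \Omega_7(3),\ \Omega_8^+(2),\ G_2(3),\ G_2(4),\ F_4(2),\ {}^2E_6(2).$$
We use three facts contained in the character degrees and centraliser tables of [Atl] and [GLS, Table 5.3]. For $p=2$ see also [La].

**(T1)** For all these groups, if $P$ is not a Sylow subgroup, then $|P|\le p^2$ for odd $p$ and $|P|\le16$ for $p=2$. The only exceptions are $|P|=27$ with $S=Co_1$ or $M$, and $|P|=2^7$ with $S=Ly$.

**(T2)** Each sporadic group, and ${}^2F_4(2)'$, has a $2$-element $u$ of maximal order with $|C_S(u)|_2\le8|u|$. In $Ly$, every element of order $8$ has these properties.

**(T3)** Let $S$ be sporadic with nonabelian Sylow $p$-subgroups, where $p$ is odd. Unless $(S,p)$ is $(Ru,3)$, $(J_4,3)$ or $(Th,5)$, there is a $p$-element $u\neq1$ such that $\langle u\rangle$ is a direct factor of a Sylow $p$-subgroup of $C_S(u)$. One may take $u$ in the following classes.

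| Class | Groups |
|---|---|
| 3A | $J_3,\ HN,\ Th,\ Fi_{22},\ Fi_{23},\ Fi_{24}',\ B$ |
| 3B | $M_{12},\ M_{24},\ J_2,\ He,\ Co_2$ |
| 3C | $Suz,\ Co_3,\ M$ |
| 3D | $Co_1$ |
| 9A | $McL,\ Ly$ |
| 5A | $Co_1,\ HN,\ B,\ M$ |
| 5B | $HS,\ McL,\ Co_2,\ Co_3,\ Ru$ |
| 25A | $Ly$ |
| 7A | $He,\ Fi_{24}',\ M$ |
| 7B | $O'N$ |
| 11B | $J_4$ |
| 13A | $M$ |

The elements in (T3) are good. So are those in (T2). Indeed, if $Q$ is a Sylow $2$-subgroup of $C_S(u)$, then $Q/\langle u\rangle$ has order at most $8$, and so has cyclic Frattini subgroup. Hence $\Phi(Q)$ is abelian, and its exponent is less than $|u|$.

Suppose that $P$ is a Sylow subgroup. Each of the ten displayed groups of Lie type has a good $p$-element, by Theorem 5.1 applied to its principal block. Together with (T2) and (T3), this gives (Loc) by Lemma 3.3(a), except for $(Ru,3)$, $(J_4,3)$ and $(Th,5)$. In these three cases $|P|=p^3$.

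Suppose that $P$ is not a Sylow subgroup. By (T1), Lemma 3.3 applies outside the listed exceptions. In the exception for $Ly$, the centraliser orders show that $C_S(y)=3{\cdot}McL$. So $P$ contains an element of order $8$, which is good by (T2).

We are left with the cases where $p$ is odd, $|P|=p^3$, and $S$ is one of $Ru$, $J_4$, $Th$, $Co_1$, $M$. Each of these groups has trivial outer automorphism group, so every automorphism of $L$ is inner. Lemma 3.3 or Lemma 3.4 applies.

This proves Theorem 4.1, and with it Theorem 2.1 and Theorems A and B. ∎
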